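\documentclass[a4paper, 12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coind}{Coind}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ann}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Just infinite Lie algebras of finite width]
      {Just infinite Lie algebras of\linebreak
       finite width over finite fields}
\author{Claude}
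\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a structure theorem for just infinite positively graded Lie
  algebras of finite width over a finite field. Either such an algebra
  is periodic, and so agrees with a loop algebra in all large degrees,
  or for every \(m\) it has an ideal of finite codimension which is a
  tensor product with a truncated polynomial algebra in \(m\)
  indeterminates. In particular, the hereditarily just infinite ones
  come from cyclic gradings of finite-dimensional simple Lie algebras.
  We deduce that every thin Lie algebra over a finite field, and more
  generally every ideally \(r\)-constrained one, is periodic or is
  commensurable with a Lie algebra of maximal class over a finite
  extension of the field. There is no restriction on the characteristic
  or on the width.
\end{abstract}

\maketitle

\section{Introduction}

A graded Lie algebra
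\[
 L=\bigoplus_{i=1}^{\infty}L_{i}
\]
has \emph{finite width} if the dimensions of the \(L_i\) are bounded. It
is \emph{just infinite} if it has infinite dimension and each of its
nonzero graded ideals has finite codimension. It is \emph{hereditarily
just infinite} if, in addition, these ideals are themselves just
infinite. Every finitely generated graded Lie algebra of infinite
dimension has a just infinite quotient. Shalev and Zelmanov~\cite{SZ}
raised the problem of classifying the algebras of finite width, and the
just infinite ones are the basic case.

In positive characteristic, work on this problem has concentrated on
width two. The algebras of \emph{maximal class} are those generated by
\(L_1\) with \(\dim L_1=2\) and \(\dim L_i=1\) for \(i\ge2\).
Shalev~\cite{Sha} found insoluble examples among loop algebras. Caranti,
Mattarei and Newman~\cite{CMN} obtained uncountably many more by
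\emph{inflation}, a construction based on the tensor product with a
truncated polynomial algebra, and the classification was completed
in~\cite{CN,Jur}. An algebra generated by \(L_1\) is \emph{ideally
\(r\)-constrained}~\cite{GM} if each nonzero graded ideal \(I\) satisfies
\(L^i\supseteq I\supseteq L^{i+r}\) for some \(i\). The case \(r=1\) with
two generators gives the \emph{thin} algebras~\cite{CMNS} and those of
maximal class. One large family of thin algebras, the Nottingham algebras
in characteristic greater than \(3\), has recently been
classified~\cite{ACM}. The examples which emerge are of two kinds: loop
algebras, and algebras built from those of maximal class, as
in~\cite{CM,ACM}, possibly over a larger field, as in~\cite{ACGMNO,AGM}.
Self-similar constructions give further non-periodic algebras of finite
width~\cite{Bar,dMP}. Periodic just infinite algebras are studied
in~\cite{GMS}. To our knowledge, no structure theorem has been available
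in positive characteristic for arbitrary width.

Here we prove such a theorem over every finite field \(\F\), of
characteristic \(p\), say. Call \(L\) \emph{periodic} if, for some \(n\)
and some \(N\ge1\), there is an isomorphism of \(L\)-modules
\(\tau\colon L_{\ge n}\to L_{\ge n+N}\) of degree \(N\). In that case
\(\mathfrak g=L_{\ge n}/(\tau-1)L_{\ge n}\) is a finite-dimensional Lie
algebra graded over \(\Z/N\Z\), and
\begin{equation}\label{eq:loop}
 L_{\ge n}\cong\bigoplus_{i\ge n}\mathfrak g_{\bar\imath}\otimes t^i .
\end{equation}
Theorem~\ref{theo:main} states that a just infinite algebra of finite
width over \(\F\) either is periodic or has, for every \(m\), an ideal of
finite codimension of the form
\[
 S\otimes\F[\eps_1,\dots,\eps_m]/(\eps_1^p,\dots,\eps_m^p).
\]
Thus the mechanism behind inflation is the only source of
non-periodicity. In Theorem~\ref{theo:hji} we show that a hereditarily
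just infinite algebra of finite width satisfies~\eqref{eq:loop} with
\(\mathfrak g\) simple. These results correspond to the division of just
infinite groups into branch groups and groups built from hereditarily
just infinite ones~\cite{Wil,Gri}, with the difference that the second
class is identified as well.

We then return to the algebras from which the question arose. By
Theorem~\ref{theo:constrained}, a non-periodic ideally \(r\)-constrained
algebra over \(\F\) shares a subalgebra of finite codimension with an
algebra of maximal class over a finite extension of \(\F\). So the two
kinds of examples above are the only ones, for any \(r\), any number of
generators and any \(p\). In Corollary~\ref{cor:groups} we show that only
the periodic kind can arise from a pro-\(p\) group.

In~\cite{ACGMNO} an algebra of maximal class is recovered from the
endomorphisms of degree zero of the module \(L^3\). We use endomorphisms
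of all degrees, and require them only to be defined in large degrees and
to commute with operators of large degree. The main difficulty, dealt
with in Section~\ref{sec:endo}, is to show that a non-scalar one exists.
The argument ends by comparing short sections of \(L\) with the
pigeonhole principle. A comparison of this kind is used in~\cite{Pio} for
finitely presented associative algebras of linear growth. Our algebras
need not be finitely presented, and Lemma~\ref{lem:key} takes the place
of that hypothesis. Nor do we assume a polynomial identity, as is done
in~\cite{PY} to obtain finite-dimensional perfect quotients of
\(L_{\ge n}\). In Section~\ref{sec:loop} we turn endomorphisms into
tensor decompositions, following ideas of Block~\cite{Blo} and
Blattner~\cite{Bla}. The proofs use neither the classification of simple
Lie algebras nor that of algebras of maximal class.

\section{Preliminaries}\label{sec:prel}

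All fields have characteristic \(p>0\). Unless we say otherwise, Lie
algebras are graded over the positive integers and modules over \(\Z\),
with finite-dimensional components, and all subspaces are graded. Modules
are right modules and derivations act on the right. A \emph{tail} of
\(V\) is a subspace \(V_{\ge n}=\bigoplus_{i\ge n}V_i\), and the
\emph{width} of \(V\) is \(\sup_i\dim V_i\). \emph{Cofinite} means of
finite codimension, and \emph{cyclic} means generated by one homogeneous
element. The shift \(V[n]\) is given by \(V[n]_i=V_{n+i}\).

In this section \(P\) is a restricted Lie algebra over a field \(\K\),
generated by its components of degree at most \(g\). A \(P\)-module is a
module for the restricted enveloping algebra \(u(P)\). We use two
elementary facts.

\begin{enumerate}
\item[(P1)] If \(V\) is finitely generated, in degrees at most \(n\),
  then \(V_i=\sum_{a=1}^gV_{i-a}P_a\) for \(i>n\). So if \(V\) has
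  infinite dimension, it does not have \(g\) consecutive zero components
  beyond degree \(n\).
\item[(P2)] Let \(Q\) be a restricted subalgebra of codimension \(m\) in
  \(P\), and let \(\sigma\) be the top degree of \(u(P)/Qu(P)\). Then
  \(\sigma<gp^m\), and \(Q\) is generated in degrees at most
  \(\sigma+g\).
\end{enumerate}
For (P2), recall that \(u(P)\) is free over \(u(Q)\) on the \(p^m\)
ordered monomials, with exponents less than \(p\), in a homogeneous basis
of \(P\) modulo \(Q\). The bound on \(\sigma\) follows from (P1). The
right ideal \(Qu(P)\) contains \(u(P)_{>\sigma}\), so it is generated in
degrees at most \(\sigma+g\). By freeness,
\(Qu(P)/Qu(P)P\cong u(Q)_{>0}/(u(Q)_{>0})^2\), and the second assertion
follows.

A \(P\)-module is \emph{torsion-free} if \(P\) annihilates none of its
nonzero elements, or equivalently if it has no nonzero finite-dimensional
submodule. It is then torsion-free over every cofinite restricted
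subalgebra. A module is \emph{just infinite} if it has infinite dimension
and its nonzero submodules are cofinite. Such a module is finitely
generated and torsion-free.

\begin{lemma}\label{lem:ji}
  A nonzero torsion-free \(P\)-module of finite width has a cyclic just
  infinite submodule.
\end{lemma}

\begin{proof}
  For a nonzero cyclic submodule \(V\) put
  \(\delta(V)=\limsup_n(\dim V_{\le n})/n\). Choose \(V\) so that
  \(\delta(V)\) exceeds the infimum of these numbers by less than
  \(1/g\). If a nonzero cyclic submodule \(V'\) of \(V\) were not
  cofinite, then (P1), applied to \(V/V'\), would give
  \(\delta(V')\le\delta(V)-1/g\).
\end{proof}

Let \(V\) and \(W\) be \(P\)-modules, with \(V\) finitely generated. A
\emph{germ} from \(V\) to \(W\) is a finite sum of homogeneous linear
maps from a tail of \(V\) to \(W\), two such sums being identified when
they agree on a tail. Germs can be composed, and \(P\) acts on them by
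\[
 (\phi\cdot x)(v)=\phi(v)x-\phi(vx).
\]
We write \(\HH(V,W)\) for the space of germs which are
\(P_{\ge n}\)-linear for some \(n\). It is the union of its
finite-dimensional \(P\)-submodules, and it does not change if \(P\) is
replaced by a cofinite restricted subalgebra.

Suppose that \(V\) is just infinite of finite width. A nonzero
homogeneous \(P\)-linear germ from \(V\) to \(V\) is then injective with
cofinite image, so it is invertible. Evaluation at a nonzero element of
large degree shows that the \(P\)-linear germs of degree zero form a
finite-dimensional division algebra. We call a \(P\)-module \(V\)
\emph{primitive} if it is just infinite of finite width and
\(\HH(V,V)=\K\).

\begin{lemma}\label{lem:primitive}
  Let \(V\) be a primitive \(P\)-module.
  \begin{enumerate}
  \item\label{it:tensor} If \(Y\) is a finite-dimensional \(P\)-module,
    then every nonzero submodule of \(V\otimes Y\) contains
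    \(V_{\ge k}\otimes y\) for some \(k\) and some nonzero \(y\in Y\).
  \item\label{it:finite} If \(W\) has finite width, then \(\HH(V,W)\) has
    finite dimension.
  \item\label{it:restrict} \(V\) is primitive over every cofinite
    restricted subalgebra of \(P\).
  \item\label{it:extend} \(V\) remains primitive under algebraic
    extensions of \(\K\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  \eqref{it:tensor} By Lemma~\ref{lem:ji} we need only consider a just
  infinite submodule \(V'\). Take a homogeneous basis of \(Y\), ordered
  by increasing degree, and let \(\pi_j\colon V'\to V\) be the coordinate
  maps. They are \(P_{\ge n}\)-linear as soon as \(P_{\ge n}\)
  annihilates \(Y\). The first nonzero one, say \(\pi_i\), is
  \(P\)-linear, and so is injective with cofinite image. Each germ
  \(\pi_j\circ\pi_i^{-1}\) lies in \(\HH(V,V)\) and is therefore a
  scalar. The claim follows.

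  \eqref{it:finite} Let \(Y\) be a finite-dimensional submodule of
  \(\HH(V,W)\). For large \(k\), evaluation is a \(P\)-linear map
  \(V_{\ge k}\otimes Y\to W\), and it is injective by~\eqref{it:tensor}.
  By (P1), \(\dim Y\) is at most \(g\) times the width of \(W\).

  \eqref{it:restrict} Put \(J=P_{\ge n}\). By Lemma~\ref{lem:ji} it
  suffices to show that a just infinite \(J\)-submodule \(U\) of \(V\) is
  cofinite. List the monomials \(r_1,\dots,r_s\) which form a basis of
  \(u(P)\) over \(u(J)\) by increasing length. As \(J\) is an ideal, each
  \(U^{(i)}=Ur_1+\dots+Ur_i\) is a \(J\)-submodule, and
  \(U^{(i)}/U^{(i-1)}\) is a homomorphic image of \(U\). Moreover
  \(U^{(s)}\) is cofinite. The last quotient of infinite dimension is
  isomorphic to a shift of \(U\), so there is a \(J\)-linear map from a
  cofinite submodule of \(V\) onto \(U\). Its germ is a nonzero scalar,
  and so \(U\) is cofinite.

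  \eqref{it:extend} A nonzero submodule of the extended module meets
  \(V\otimes\E\) for some finite extension \(\E\) of \(\K\), so it is
  cofinite by~\eqref{it:tensor}. Tails of \(V\) are finitely generated
  over each \(P_{\ge n}\), so the formation of \(\HH(V,V)\) commutes with
  extension of scalars.
\end{proof}

\begin{lemma}\label{lem:induced}
  Let \(\K\) be algebraically closed and let \(V\) be a just infinite
  \(P\)-module of finite width. Suppose that \(V\) is not primitive, and
  that there is no nonzero \(P\)-linear germ of positive degree from
  \(V\) to \(V\). Then there are a restricted subalgebra \(Q\) of
  codimension \(1\) in \(P\) and a cyclic just infinite \(Q\)-submodule
  \(U\) of \(V\) such that \(U\otimes_{u(Q)}u(P)\to V\) is injective.
\end{lemma}

\begin{proof}
  The hypotheses imply that all \(P\)-linear germs from \(V\) to \(V\)
  are scalars. The module \(\HH(V,V)/\K\) has a nonzero homogeneous
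  element annihilated by \(P\). Hence there are a homogeneous germ
  \(\eps\) and a nonzero linear form \(\chi\) on \(P\) such that
  \(\eps\cdot y=\chi(y)\) for all \(y\in P\). The degree of \(\eps\) is
  negative, and \(\eps^p\) is \(P\)-linear, so \(\eps^p=0\).

  Let \(Q=\ker\chi\), the stabiliser of \(\eps\), and take a homogeneous
  \(x\) with \(\chi(x)=-1\). On a suitable tail of \(V\) the map \(\eps\)
  is \(Q\)-linear and satisfies \(\eps(vx)=\eps(v)x+v\). Its kernel on
  this tail is nonzero, and we choose \(U\) inside it by
  Lemma~\ref{lem:ji}. For \(v\in U\) we have \(\eps(vx^i)=ivx^{i-1}\). So
  if \(\sum_{i=0}^sv_ix^i=0\) with \(v_i\in U\) and \(s<p\), then
  applying \(\eps^s\) gives \(v_s=0\).
\end{proof}

\begin{lemma}\label{lem:tails}
  Let \(L\) be an insoluble Lie algebra which is a just infinite module
  for a restricted algebra \(G\supseteq\ad L\) of derivations. Every tail
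  \(T\) of \(L\) is finitely generated and has trivial centraliser in
  \(L\), and no nonzero derivation of \(L\) vanishes on \(T\). The germs
  from \(L\) to \(L\) which commute with the adjoint action of some tail
  form a commutative algebra.
\end{lemma}

\begin{proof}
  Both \([T,T]\) and the centraliser of \(T\) are \(G\)-submodules. No
  tail is abelian, so the former is cofinite and the latter is zero. A
  derivation which vanishes on \(T\) maps \(L\) into the centraliser of
  \(T\). Finally, two germs \(b\) and \(b'\) as in the statement satisfy
  \(bb'[v,w]=[bv,b'w]=b'b[v,w]\) for \(v\) and \(w\) of large degree.
\end{proof}

Over a finite field we can take limits of modules. Given a sequence of
\(P\)-modules of bounded width, choose bases for all their components. By
a diagonal argument there is a subsequence along which, for each \(i\),
the dimension of the \(i\)-th component and the matrix of each
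homogeneous element of \(P\) on it are eventually constant. The eventual
values define a \(P\)-module, which we call a \emph{limit} of the
sequence. Distinguished elements, and homogeneous bilinear maps between
such modules, can be carried to the limit in the same way.

\section{From finite width to endomorphisms}\label{sec:endo}

For the rest of the paper \(\F\) is a finite field. Our first result says
that an element which satisfies enough of the relations of a primitive
module is detected by operators taken from any long enough interval of
large degrees.

\begin{lemma}\label{lem:key}
  Let \(P\) be a finitely generated restricted Lie algebra over \(\F\),
  and let \(I\) be an ideal of \(P\) of finite width which is finitely
  generated as a \(P\)-module. Let \(V\) be a primitive \(P\)-module
  generated by \(v\in V_0\), and let \(\ann\) be the annihilator of \(v\)
  in \(u(P)\). Assume that no tail of \(I\) annihilates \(v\). For every
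  \(e\) there is an integer \(k\ge1\) with the following property.

  Let \(t\ge2k\), and let \(N\) be a \(P\)-module of width at most \(e\)
  in which \(P\) annihilates no nonzero element of \(N_{\le t}\). If
  \(z\in N_0\) satisfies
  \[
   z\ann_{\le k}=0\qquad\text{and}\qquad zI_j=0\quad\text{for }t-k<j\le t,
  \]
  then \(z=0\).
\end{lemma}

\begin{proof}
  Suppose that for each \(k\) there is a counterexample
  \((t_k,N^{(k)},z_k)\). Pass to a subsequence along which the
  \(N^{(k)}\) and the \(z_k\) have a limit. The limit module is
  torsion-free, and the limit \(z\) of the \(z_k\) is nonzero and
  annihilated by \(\ann\). Thus \(zu(P)\) is a nonzero torsion-free
  quotient of \(V\), and so it is isomorphic to \(V\). It follows that
  \(zI_j\ne0\) for infinitely many \(j\). So for large \(k\) there is a
  largest \(j_k\le t_k\) with \(z_kI_{j_k}\ne0\), and \(j_k\to\infty\).
  Note that \(j_k+k\le t_k\).

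  Since \(z_k\ann_{\le k}=0\), there are well-defined bilinear maps
  \[
   V_{\le k}\times I[j_k]\to N^{(k)}[j_k],\qquad
   (vr,y)\mapsto(z_kr)y\qquad(r\in u(P)_{\le k}).
  \]
  Pass to a further subsequence along which the modules \(I[j_k]\), the
  modules \(N^{(k)}[j_k]\) and these maps have limits \(Y\), \(W\) and
  \(\beta\colon V\times Y\to W\). The module \(W\) has finite width, and
  it is torsion-free because \(t_k-j_k\to\infty\). We have
  \begin{equation}\label{eq:beta}
   \beta(w,y)x=\beta(wx,y)+\beta(w,yx)\qquad(x\in P),
  \end{equation}
  and the choice of \(j_k\) gives \(\beta(v,Y_0)\ne0\) and
  \(\beta(v,Y_{>0})=0\). As \(v\) generates \(V\), it follows
  from~\eqref{eq:beta} that \(\beta(V,Y_{>0})=0\).

  Put \(\phi_y=\beta(\,\cdot\,,y)\), so that \(\phi_y\cdot x=\phi_{yx}\).
  If \(y\in Y_{-s}\), then \(\phi_y\) is \(P_{>s}\)-linear. Hence
  \(y\mapsto\phi_y\) induces a homomorphism of graded modules
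  \(Y\to\HH(V,W)\). By Lemma~\ref{lem:primitive}\eqref{it:finite} it
  vanishes on \(Y_{\le-s}\) for some \(s\). But \(Y_{\le-s}\) generates
  \(Y\), by (P1) for \(I\), since \(j_k\to\infty\). So every \(\phi_y\)
  vanishes on a tail of \(V\). When \(y\in Y_0\) the map \(\phi_y\) is
  \(P\)-linear, so its image is a finite-dimensional submodule of \(W\),
  and is zero. This contradicts \(\beta(v,Y_0)\ne0\).
\end{proof}

The next result is the core of the paper.

\begin{prop}\label{prop:core}
  Let \(L\) be an insoluble Lie algebra of finite width over \(\F\), and
  let \(G\supseteq\ad L\) be a finitely generated restricted algebra of
  derivations of \(L\). Then \(L\) is not a primitive \(G\)-module.
\end{prop}

\begin{proof}
  Suppose that it is. Let \(d\) be the width of \(L\), and let \(G\) be
  generated in degrees at most \(g\). By Lemma~\ref{lem:tails} we may
  identify \(L\) with the ideal \(\ad L\) of \(G\). A bar will denote
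  extension of scalars to the algebraic closure \(\bar\F\).

  Let \(\Lambda\) be a limit of the \(G\)-modules \(L[1],L[2],\dots\). It
  has width at most \(d\), and it is nonzero by (P1). By
  Lemma~\ref{lem:tails}, each tail of \(L\) has a finite generating set,
  and this set has no common kernel on \(L\). It therefore has none on
  \(\Lambda\), or on \(\bar\Lambda\). So no tail of \(L\) annihilates a
  nonzero element of \(\bar\Lambda\). If \(V\) is a nonzero
  \(G_{\ge n}\)-submodule of \(\bar\Lambda\), then
  \(\{a\in L\mid Va=0\}\) is a \(G_{\ge n}\)-submodule of \(L\) which
  contains no tail. Thus Lemma~\ref{lem:primitive}\eqref{it:restrict}
  gives
  \begin{equation}\label{eq:faithful}
   Va\ne0\qquad\text{for every nonzero }a\in L.
  \end{equation}

  \emph{Step 1: a descending chain.} Let \(P\) be a cofinite restricted
  subalgebra of \(\bar G\), say with \(P\supseteq\bar G_{\ge n}\), and
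  let \(V\) be a just infinite \(P\)-submodule of \(\bar\Lambda\). We
  claim that there is no nonzero \(P\)-linear germ \(\tau\) of positive
  degree from \(V\) to \(V\). Otherwise a tail \(T\) of \(V\) is a free
  \(\bar\F[\tau]\)-module of finite rank, and
  \(A=\End_{\bar\F[\tau]}(T)\) is a \(\bar G_{\ge n}\)-module of finite
  width. By~\eqref{eq:faithful}, the representation
  \(\rho\colon\bar L_{\ge n}\to A\) has a nonzero germ. The \(\tau^i\rho\)
  are then nonzero elements of \(\HH(\bar L,A)\) of distinct degrees,
  which is impossible by Lemma~\ref{lem:primitive}.

  Start with \(P^{(0)}=\bar G\) and a cyclic just infinite submodule
  \(V^{(0)}\) of \(\bar\Lambda\). As long as \(V^{(m)}\) is not a
  primitive \(P^{(m)}\)-module, the claim allows us to apply
  Lemma~\ref{lem:induced}. We obtain a restricted subalgebra
  \(P^{(m+1)}\), with \(P^{(m)}=P^{(m+1)}\oplus\bar\F x_{m+1}\) and
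  \(x_{m+1}\) homogeneous, and a cyclic just infinite
  \(P^{(m+1)}\)-submodule \(V^{(m+1)}\) of \(V^{(m)}\). Induction of
  modules is exact and transitive, so at each stage the map
  \begin{equation}\label{eq:induced}
   V^{(m)}\otimes_{u(P^{(m)})}u(\bar G)\to\bar\Lambda
  \end{equation}
  is injective.

  \emph{Step 2: the chain stops.} Suppose that it does not. If \(s\) of
  the \(x_i\) have degree at most \(n\), then~\eqref{eq:induced}, for
  large \(m\), yields \(p^s\) independent elements in \(s(p-1)n+1\)
  consecutive components of \(\bar\Lambda\). Thus
  \(p^s\le d(s(p-1)n+1)\), and so \(s=O(\log n)\). Hence the set
  \(\Omega\) of positive integers which are not degrees of any \(x_i\)
  contains arbitrarily long intervals. If \(j\in\Omega\), then \(L_j\)
  lies in every \(P^{(m)}\).

  Let \(a\) be a nonzero homogeneous element of \(L\). For some \(k\) the
  space \(a\,u(G)_{\le k}\) contains generators of a tail of \(L\).
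  Suppose that \([a,L_i]=0\) for \(j\le i\le j+k\). Repeated use of the
  identity \([ax,w]=[a,w]x-[a,wx]\) shows that \(L_j\) centralises
  \(a\,u(G)_{\le k}\), so \(L_j=0\). By (P1), every sufficiently long
  interval therefore contains an \(i\) with \([a,L_i]\ne0\). Put
  \(c=d(g+1)\). We can now choose homogeneous elements \(a_1,\dots,a_c\)
  of \(L\), one after another and with degrees in \(\Omega\), such that
  the left-normed commutator \(b=[a_1,\dots,a_c]\) is nonzero.

  Take \(m\) with \(p^m>\deg b\). If the sum of \(p^m\) consecutive
  components of \(V^{(m)}\) has dimension \(e\), then~\eqref{eq:induced}
  and (P2) give \(ep^m\le d(p^m+gp^m)\), that is, \(e\le c\). Apply the
  \(a_i\), in any order, to a homogeneous element of \(V^{(m)}\). If the
  result were nonzero, we would have \(c+1\) nonzero elements of
  \(V^{(m)}\) of distinct degrees within \(p^m\) consecutive components.
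  Hence \(V^{(m)}b=0\), contrary to~\eqref{eq:faithful}.

  So some \(V^{(m)}\) is primitive. Both \(P^{(m)}\) and a generator of
  \(V^{(m)}\) are defined over a finite extension of \(\F\), and by
  Lemma~\ref{lem:primitive}\eqref{it:extend} we may replace \(\F\) by
  this extension. After shifting \(\Lambda\), we have a cofinite
  restricted subalgebra \(P\) of \(G\) and an element \(v\in\Lambda_0\)
  which generates a primitive \(P\)-module.

  \emph{Step 3: an endomorphism of positive degree.} Let \(I\) be a tail
  of \(L\) contained in \(P\). Take \(\ann\) and \(k\) as in
  Lemma~\ref{lem:key}, with \(e=2d\), and let \(P\) be generated in
  degrees at most \(h\). By the definition of \(\Lambda\), for infinitely
  many \(n\) there is a nonzero \(z_n\in L_n\) with
  \(z_n\ann_{\le k}=0\). For such an \(n\), and for \(t\ge2k\), consider
  the \(P\)-module
  \[
   T(n,t)=L[n]_{>t-k}\big/L[n]_{>t+h}
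  \]
  together with the linear maps \(I_j\to T(n,t)_j\), \(y\mapsto[z_n,y]\),
  for \(t-k<j\le t\). These data are described by a bounded number of
  matrices over \(\F\) of size at most \(d\). So, for each \(t\), they
  fall into at most \(\nu\) isomorphism classes, where \(\nu\) does not
  depend on \(t\). Among \(\nu+1\) values of \(n\) we can therefore find
  \(n<n'\) whose data are isomorphic for infinitely many \(t\).

  Fix one such \(t\), and let \(W\) be the quotient of
  \(L[n]\oplus L[n']\) by its components of degree greater than \(t+h\).
  The graph \(\Delta\) of the isomorphism \(T(n,t)\to T(n',t)\) is a
  submodule of \(W\), and \(z=(z_n,z_{n'})\) satisfies
  \(zI_j\subseteq\Delta\) for \(t-k<j\le t\). Let \(\Delta'\) be the
  largest submodule of \(W\) which agrees with \(\Delta\) in degrees
  greater than \(t\). By maximality, \(P\) annihilates no nonzero element
  of \((W/\Delta')_{\le t}\). Lemma~\ref{lem:key} now shows that
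  \(z\in\Delta'\).

  The intersection of \(\Delta'\) with the second summand of \(W\)
  vanishes in degrees \(t+1,\dots,t+h\). As \(L\) is torsion-free, (P1)
  shows that this intersection is zero. Hence \(z_nr=0\) implies
  \(z_{n'}r=0\) for \(r\in u(P)_{\le t}\). Since \(t\) is arbitrarily
  large, \(z_nr\mapsto z_{n'}r\) is a well-defined \(P\)-linear map from
  \(z_nu(P)\) onto \(z_{n'}u(P)\). Both of these submodules are cofinite
  in \(L\), by Lemma~\ref{lem:primitive}\eqref{it:restrict}. We have
  found a nonzero element of \(\HH(L,L)\) of degree \(n'-n>0\), a
  contradiction.
\end{proof}

\section{From endomorphisms to loop algebras}\label{sec:loop}

From now on \(L\) is a just infinite Lie algebra of finite width over
\(\F\), and \(G\) is the restricted subalgebra of \(\Der L\) generated by
\(\ad L\). Since \([L,L]\) is cofinite, both \(L\) and \(G\) are finitely
generated. Note that \(L\) is periodic exactly when there is a nonzero
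\(G\)-linear germ of nonzero degree from \(L\) to \(L\). The soluble case
is easy (compare~\cite{GMS}).

\begin{lemma}\label{lem:soluble}
  If \(L\) is soluble, then it is periodic.
\end{lemma}

\begin{proof}
  There is a cofinite abelian ideal \(A\), and it is a finitely generated
  \(L/A\)-module. Let \(x\) run over a homogeneous basis of \(L\) modulo
  \(A\). For a large power \(q\) of \(p\), each \((\ad x)^q\) is an
  \(L\)-endomorphism of \(A\). If they were all zero, then \(A\) would
  have finite dimension by the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

We recall the coinduced algebras of~\cite{Bla}. Let \(\E\) be a finite
extension of \(\F\) and put \(G_\E=G\otimes\E\). Let \(P\) be a
restricted subalgebra of \(G_\E\) of codimension \(m\), acting by
derivations on an \(\E\)-algebra \(S\). Then
\[
 \Coind S=\Hom_{u(P)}(u(G_\E),S)
\]
is an algebra under convolution, and \(G_\E\) acts on it by derivations
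through \((f\cdot y)(r)=f(yr)\). Let \(x_1,\dots,x_m\) be a homogeneous
basis of \(G_\E\) modulo \(P\). The ordered monomials in the \(x_i\) with
exponents less than \(p\) span a subcoalgebra. Evaluation on them
identifies \(\Coind S\) with \(S\otimes_\E\OO\), where
\[
 \OO=\Coind\E\cong\E[\eps_1,\dots,\eps_m]/(\eps_1^p,\dots,\eps_m^p),
 \qquad\deg\eps_i=-\deg x_i .
\]

\begin{prop}\label{prop:block}
  Suppose that \(L\) is not periodic. Then the \(G\)-linear germs from
  \(L\) to \(L\) form a finite field \(\E\). Given \(n\), let \(B\) be
  the algebra of \(G_{\ge n}\)-linear germs from \(L\) to \(L\). There
  are \(P\) and a Lie \(\E\)-algebra \(S\) as above, and a cofinite ideal
  \(I\) of \(L\) inside any prescribed tail, with isomorphisms of
  algebras
  \[
   B\cong\OO,\qquad I\cong\Coind S=S\otimes_\E\OO
  \]
  which respect the actions of \(G\) and \(B\). The algebra \(S\) is
  insoluble, has finite width, and is a just infinite \(P\)-module. The
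  image of \(P\) in \(\Der_\E S\) contains \(\ad S\).
\end{prop}

\begin{proof}
  By Lemmas~\ref{lem:soluble} and~\ref{lem:tails}, \(L\) is insoluble and
  \(B\) is commutative. The \(G\)-linear germs have degree zero, so they
  form a finite field \(\E\). If \(b\in B\) is nonzero and homogeneous,
  then the top component of the finite-dimensional module
  \(b\cdot u(G)\) lies in \(\E\). Hence \(B=\E\oplus\mm\), where
  \(\mm=B_{<0}\), and \(b\) is determined by the map which sends
  \(r\in u(G/G_{\ge n})\) to \(b\cdot r\) modulo \(\mm\). It follows that
  \(B\) has finite dimension and that \(\mm\) is nilpotent.

  Represent a homogeneous basis of \(B\) on a tail of \(L_{\ge n}\) on
  which the multiplication table of \(B\) and the formulae for the action
  of \(G\) are valid. For large \(k\), the space \(I=BL_{\ge k}\) lies in
  this tail. It is a cofinite ideal of \(L\) and a Lie algebra over
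  \(B\), and \(G_\E\) acts on both \(I\) and \(B\). Put
  \[
   P=\{x\in G_\E\mid\mm\cdot x\subseteq\mm\},\qquad S=I/\mm I.
  \]
  Then \(P\) is a restricted subalgebra which contains
  \((G_\E)_{\ge n}\), and hence \(\ad I\). It acts on \(S\), and it acts
  trivially on \(B/\mm=\E\). Sending an element \(w\) to the map
  \(r\mapsto wr\), reduced modulo \(\mm\), gives \(G\)-linear algebra
  homomorphisms \(B\to\OO\) and \(\theta\colon I\to\Coind S\).

  We have seen that the first is injective. The maximal ideal of \(\OO\)
  modulo its square is the dual of \(G_\E/P\), and \(\mm\) maps onto this
  space by the definition of \(P\). So \(B\cong\OO\). The map \(\theta\)
  is \(B\)-linear and induces the identity of \(S\) modulo \(\mm\). As
  \(\mm\) is nilpotent, \(\theta\) is surjective and \(S\) has infinite
  dimension. The kernel of \(\theta\) is then an ideal of \(L\) of
  infinite codimension, so it is zero.

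  Clearly \(S\) is insoluble and has finite width. If \(S'\) is a nonzero
  \(P\)-submodule of \(S\), then \(\Coind S'=S'\otimes_\E\OO\) is a
  nonzero ideal of \(L\), so \(S'\) is cofinite.
\end{proof}

Write \(\OO_m=\F[\eps_1,\dots,\eps_m]/(\eps_1^p,\dots,\eps_m^p)\), graded
by assigning some negative degrees to the \(\eps_i\).

\begin{theorem}\label{theo:main}
  Let \(L\) be a just infinite graded Lie algebra of finite width over a
  finite field. Exactly one of the following holds:
  \begin{enumerate}
  \item\label{it:periodic} \(L\) is periodic;
  \item\label{it:branch} \(L\) is insoluble and, for every \(m\), it has
    a cofinite ideal of the form \(S\otimes\OO_m\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  Suppose that \(L\) is not periodic. If the dimension of the algebra
  \(B\) in Proposition~\ref{prop:block} is unbounded as \(n\) grows,
  then~\eqref{it:branch} holds, since surplus indeterminates can be
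  absorbed into \(S\). Otherwise choose \(n\) so that \(B=\HH(L,L)\).

  Let \(\phi\) be an \(\E\)-linear germ from \(S\) to \(S\) which
  commutes with \(J=(G_\E)_{\ge k}\), for some \(k\ge n\). If \(y\in J\)
  and \(r\) is an ordered monomial in the \(x_i\), then \(yr\) is a sum
  of terms \(r'y'\), where \(r'\) is such a monomial and \(y'\in J\). So
  \(\phi\otimes1\) commutes with the action of \(J\) on
  \(S\otimes_\E\OO\), and it lies in \(\HH(L,L)=B\cong\OO\). Hence
  \(\phi\) is a scalar. Thus \(S\) is a primitive module for the image of
  \(P\) in \(\Der_\E S\), which is finitely generated by (P2). This
  contradicts Proposition~\ref{prop:core}.

  It remains to show that the two cases exclude each other. Let \(L\) be
  insoluble and periodic, with \(\tau\) and \(n\) as in the definition.
  Then \(L_{\ge n}[\tau^{-1}]\) is free over \(\F[\tau,\tau^{-1}]\), of
  finite rank \(s\), say. If \(S\otimes\OO_m\) is a cofinite ideal, then
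  by Lemma~\ref{lem:tails} the \(\eps_i\) act on this module as commuting
  nilpotent matrices. Their product is nonzero, so \(m<s\).
\end{proof}

\begin{theorem}\label{theo:hji}
  Let \(L\) be a hereditarily just infinite graded Lie algebra of finite
  width over a finite field \(\F\). There is a finite-dimensional central
  simple Lie algebra \(\mathfrak g\) over a finite extension of \(\F\),
  graded over some \(\Z/N\Z\), such that
  \[
   L_{\ge n}\cong\bigoplus_{i\ge n}\mathfrak g_{\bar\imath}\otimes t^i
  \]
  for all sufficiently large \(n\).
\end{theorem}

\begin{proof}
  Neither an abelian algebra nor an algebra \(S\otimes\OO_1\) is just
  infinite. So \(L\) is insoluble, and it is periodic by
  Theorem~\ref{theo:main}. Let \(C\) be the commutative algebra of germs
  in Lemma~\ref{lem:tails}. The tails of \(L\) are just infinite, so the
  nonzero homogeneous elements of \(C\) are invertible and \(C_0\) is a
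  finite field \(\E\). By periodicity \(C=\E[\tau,\tau^{-1}]\), where
  \(\tau\) has some degree \(N>0\).

  For large \(n\) the tail \(L_{\ge n}\) is a Lie algebra over
  \(\E[\tau]\), and \(\tau\) maps it bijectively onto \(L_{\ge n+N}\).
  So~\eqref{eq:loop} holds with
  \(\mathfrak g=L_{\ge n}/(\tau-1)L_{\ge n}\). A nonzero proper graded
  ideal of \(\mathfrak g\) would give a nonzero ideal of \(L_{\ge n}\) of
  infinite codimension, so \(\mathfrak g\) is graded simple. A
  homogeneous element of the centroid of \(\mathfrak g\) lifts to \(C\),
  so this centroid is \(\E\). By the graded density theorem
  \cite[Section~2.1]{EK}, the multiplication algebra of \(\mathfrak g\)
  is \(\End_\E(\mathfrak g)\). Hence \(\mathfrak g\) is central simple.
\end{proof}

\begin{rem}
  A periodic algebra is determined by a finite amount of data. So there
  are only countably many hereditarily just infinite algebras of finite
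  width over \(\F\), and each has a rational Hilbert series. For \(p>3\),
  the algebra \(\mathfrak g\) is a form of a simple Lie algebra of
  classical, Cartan or Melikian type~\cite{Str}.
\end{rem}

\begin{rem}
  The finiteness of \(\F\) is essential to the counting in Step~3 of
  Proposition~\ref{prop:core}. In characteristic zero the positive part
  of the Witt algebra is hereditarily just infinite and not periodic. We
  do not know whether Theorem~\ref{theo:main} holds over infinite fields
  of positive characteristic.
\end{rem}

\section{From ideally constrained to maximal class}\label{sec:maximal}

Let \(L\) be an ideally \(r\)-constrained Lie algebra of infinite
dimension over \(\F\). It is just infinite. It also has finite width,
since \(L_{i+r}=v\,u(G)_r\) for each nonzero \(v\in L_i\).

Suppose that \(L\) is not periodic, and take \(I\cong S\otimes_\E\OO\)
and \(P\) as in Proposition~\ref{prop:block}. Let \(-\sigma\) be the
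lowest degree of \(\OO\). Since \(G\) is generated in degree \(1\), it
follows from (P1) and (P2) that \(\OO\) is nonzero in every degree from
\(-\sigma\) to \(0\), and that \(P\) is generated in degrees at most
\(\sigma+1\). By the proof of Theorem~\ref{theo:main} we can make
\(\sigma\) as large as we wish.

\begin{lemma}\label{lem:section}
  Assume that \(\sigma\ge2r\). Let \(M_1\) be the image of
  \(P_{\le\sigma+1}\) in \(\Der_\E S\), and let \(M\) be the Lie
  \(\E\)-algebra which it generates. Then \(M\) is graded by the length
  of commutators in \(M_1\), and \(\dim_\E M_a=1\) for all large \(a\).
  Apart from the grading, a tail of \(M\) is isomorphic to a tail of
  \(S\). Moreover \(M\) is ideally \(r'\)-constrained for some \(r'\),
  and it is not periodic.
\end{lemma}

\begin{proof}
  In this proof \emph{degree} refers to the grading inherited from \(L\).
  Let \(0\ne s\in S_e\) and \(S'=s\,u(P)\). The ideal
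  \(S'\otimes_\E\OO\) of \(L\) has a nonzero element of degree
  \(e-\sigma\), so it contains \(L_{\ge e-\sigma+r}\). Hence
  \[
   S_{\ge e-\sigma+r}\subseteq S'\subseteq\E s+S_{>e}.
  \]
  So \(S\) has a homogeneous basis \(s_1,s_2,\dots\) in which the degree
  increases by at least \(\sigma-r+1\) at each step, and the submodule
  generated by \(s_j\) contains all later basis elements. Since
  \(2(\sigma-r+1)>\sigma+1\), we have \(s_jM_1\subseteq\E s_{j+1}\).
  Equality holds, because \(M_1\) generates the image \(R\) of \(P\) in
  \(\Der_\E S\) as a restricted algebra. A commutator of length \(a\) in
  \(M_1\) raises subscripts by \(a\), so these commutators span the
  components \(M_a\) of a grading of \(M\).

  We have \([R,R]=[M,M]\), and \(\ad S\subseteq R\). So \(\ad s_j\in M\)
  for \(j\ge2\). Conversely, \([R,R]\) is the image of
  \([P,P]\subseteq(\ad L)\otimes\E\), so its components of large degree
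  lie in \(\ad S\). Thus \(M\) and \(\ad S\cong S\) agree in large
  degrees, where their components have dimension at most \(1\). Each
  \(M_a\) is spanned by elements which are homogeneous for the degree. It
  follows that there is an integer \(c\) such that
  \(M_a=\E\ad s_{a+c}\) for all large \(a\).

  By Lemma~\ref{lem:tails}, no nonzero element of \(M\) centralises a
  tail of \(M\). So every nonzero ideal of \(M\) contains a tail. Only
  finitely many homogeneous elements of \(M\) lie outside its components
  of dimension \(1\), so \(M\) is ideally \(r'\)-constrained for some
  \(r'\).

  If \(M\) were periodic, there would be an injective \(P\)-linear map on
  a tail of \(S\) which raises subscripts by a fixed positive amount.
  This tail is a cyclic \(P\)-module, so the map is homogeneous of
  positive degree. Applying \(\Coind\) to it would show that \(L\) is
  periodic.
\end{proof}

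We recall one fact about inflation from \cite[Section~6]{CMN}. If \(K\)
is a graded ideal of codimension \(1\) in an infinite-dimensional Lie
algebra of maximal class over \(\E\), then \(K\otimes\E[\eps]/(\eps^p)\)
is an ideal of codimension \(1\) in another Lie algebra of maximal class
over \(\E\).

\begin{theorem}\label{theo:constrained}
  Let \(L\) be an infinite-dimensional ideally \(r\)-constrained Lie
  algebra over a finite field \(\F\). Either \(L\) is periodic, or there
  is a Lie algebra \(N\) of maximal class over a finite extension of
  \(\F\) such that \(L\) and \(N\) have cofinite subalgebras which are
  isomorphic as \textup{(}ungraded\textup{)} Lie \(\F\)-algebras.
\end{theorem}

\begin{proof}
  Suppose that \(L\) is not periodic, and construct \(M\) as in
  Lemma~\ref{lem:section}. The lemma applies again, with \(M\) in place
  of \(L\) and \(\E\) in place of \(\F\). We mark the resulting objects
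  with an asterisk. Choose \(I^*\) inside a tail \(M_{\ge n}\) whose
  components have dimension \(1\), and arrange that
  \(q=\sigma^*+1\ge n\). Note that \(\E^*=\E\).

  The algebra \(S^*\otimes_\E\OO^*\) has width \(1\), and \(\OO^*\) is
  nonzero in \(q\) consecutive degrees. So the degrees of distinct
  nonzero components of \(S^*\) differ by at least \(q\). Hence
  \(P^*_{<q}\) annihilates \(S^*\), and \(M^*_1\) is the image of
  \(P^*_q\). For \(a\ge2\) it follows that \(M^*_a\) is the image of a
  subspace of \([G^*,G^*]_{aq}=\ad M_{aq}\). Thus \(\dim_\E M^*_a=1\) for
  every \(a\ge2\).

  The bracket is now an alternating form on \(M^*_1\), and it is
  nondegenerate because \(M^*\) has trivial centre. Suppose that
  \(\dim_\E M^*_1\ge4\). Then every \(z\in M^*_1\) commutes with some
  \(x,y\in M^*_1\) such that \([x,y]\ne0\). This gives \([M^*_2,z]=0\),
  and so \(M^*_3=0\), which is false. Therefore \(M^*\) has maximal
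  class.

  By the two applications of Lemma~\ref{lem:section}, \(L\) has a
  cofinite subalgebra isomorphic to
  \(T\otimes_\E\OO^*\otimes_\E\OO\), where \(T\) is a tail of \(M^*\).
  Inflating \(M^*\) once for each indeterminate of
  \(\OO^*\otimes_\E\OO\) produces the required algebra \(N\).
\end{proof}

Our last result applies in particular to every infinite thin pro-\(p\)
group~\cite{CMNS}, for every prime \(p\).

\begin{cor}\label{cor:groups}
  Let \(\Gamma\) be an infinite finitely generated pro-\(p\) group whose
  lower central factors \(\gamma_i/\gamma_{i+1}\) are elementary abelian.
  If the Lie algebra \(L=\bigoplus_i\gamma_i/\gamma_{i+1}\) is ideally
  \(r\)-constrained, then it is periodic.
\end{cor}

\begin{proof}
  Suppose that \(L\) is not periodic, so that it is insoluble. Let
  \(a_i\) be the largest \(a\le i\) such that
  \(\gamma_i^p\le\gamma_{i+a}\). For \(h\in\gamma_i\) and \(x\in\Gamma\)
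  we have \([h,x]^p\equiv[h^p,x]\) modulo \(\gamma_{2i+1}\), so
  \(a_{i+1}\ge a_i\). If \(a_i=a\) for all large \(i\), then the \(p\)-th
  power map induces a nonzero \(L\)-linear germ of degree \(a\ge1\),
  which is excluded. So \(a_i\to\infty\).

  Thus, for each \(c\) and all large \(i\), the section
  \(\gamma_i/\gamma_{i+c}\) is an \(\F_p\Gamma\)-module, and
  \((x-1)^p=x^p-1\) on it. Take \(x\in\gamma_j\). Tails of \(L\) have
  trivial centraliser, so \(x^p\in\gamma_{pj}\). The derivations
  \((\ad x\gamma_{j+1})^p\) and \(\ad(x^p\gamma_{pj+1})\) agree on a
  tail, so they are equal by Lemma~\ref{lem:tails}. Hence \(G=\ad L\).

  In the proof of Lemma~\ref{lem:section}, the restricted algebra \(R\)
  now agrees with \(\ad S\), and so with \(M\), in large degrees. Since
  \(G^*\) is the image of \(R\) in \(\Der M\), we have
  \(\dim_\E G^*_q=1\) for large \(q\). But the proof of
  Theorem~\ref{theo:constrained} shows that, for arbitrarily large \(q\),
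  a subspace of \(G^*_q\) maps onto the \(2\)-dimensional space
  \(M^*_1\). This is a contradiction.
\end{proof}

\begin{thebibliography}{ACG\textsuperscript{+}21}

\bibitem[ACG\textsuperscript{+}21]{ACGMNO}
M.~Avitabile, A.~Caranti, N.~Gavioli, V.~Monti, M.~F. Newman, and
E.~A. O'Brien, \emph{Thin subalgebras of Lie algebras of maximal class},
arXiv:2101.11982.

\bibitem[ACM26]{ACM}
M.~Avitabile, A.~Caranti, and S.~Mattarei, \emph{Classification of
Nottingham algebras}, arXiv:2603.03982.

\bibitem[AGM25]{AGM}
M.~Avitabile, N.~Gavioli, and V.~Monti, \emph{Ideally \(r\)-constrained
graded Lie subalgebras of maximal class algebras}, J. Lie Theory
\textbf{35} (2025), 411--418.

\bibitem[Bar15]{Bar}
L.~Bartholdi, \emph{Self-similar Lie algebras}, J. Eur. Math. Soc.
\textbf{17} (2015), 3113--3151.

\bibitem[Bla69]{Bla}
R.~J. Blattner, \emph{Induced and produced representations of Lie
algebras}, Trans. Amer. Math. Soc. \textbf{144} (1969), 457--474.

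\bibitem[Blo69]{Blo}
R.~E. Block, \emph{Determination of the differentiably simple rings with
a minimal ideal}, Ann. of Math. (2) \textbf{90} (1969), 433--459.

\bibitem[CM99]{CM}
A.~Caranti and S.~Mattarei, \emph{Some thin Lie algebras related to
Albert--Frank algebras and algebras of maximal class}, J. Austral. Math.
Soc. Ser. A \textbf{67} (1999), 157--184.

\bibitem[CMN97]{CMN}
A.~Caranti, S.~Mattarei, and M.~F. Newman, \emph{Graded Lie algebras of
maximal class}, Trans. Amer. Math. Soc. \textbf{349} (1997), 4021--4051.

\bibitem[CMNS96]{CMNS}
A.~Caranti, S.~Mattarei, M.~F. Newman, and C.~M. Scoppola, \emph{Thin
groups of prime-power order and thin Lie algebras}, Quart. J. Math.
Oxford Ser. (2) \textbf{47} (1996), 279--296.

\bibitem[CN00]{CN}
A.~Caranti and M.~F. Newman, \emph{Graded Lie algebras of maximal class.
II}, J. Algebra \textbf{229} (2000), 750--784.

\bibitem[dMP17]{dMP}
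O.~A. de~Morais~Costa and V.~Petrogradsky, \emph{Fractal just infinite
nil Lie superalgebra of finite width}, arXiv:1707.06614.

\bibitem[EK13]{EK}
A.~Elduque and M.~Kochetov, \emph{Gradings on simple Lie algebras},
Math. Surveys Monogr., vol.~189, Amer. Math. Soc., 2013.

\bibitem[GM02]{GM}
N.~Gavioli and V.~Monti, \emph{Ideally constrained Lie algebras},
J. Algebra \textbf{253} (2002), 31--49.

\bibitem[GMS04]{GMS}
N.~Gavioli, V.~Monti, and C.~M. Scoppola, \emph{Just infinite periodic
Lie algebras}, Finite groups 2003, de Gruyter, 2004, pp.~73--85.

\bibitem[Gri00]{Gri}
R.~I. Grigorchuk, \emph{Just infinite branch groups}, New horizons in
pro-\(p\) groups, Progr. Math., vol.~184, Birkh\"auser, 2000,
pp.~121--179.

\bibitem[Jur05]{Jur}
G.~Jurman, \emph{Graded Lie algebras of maximal class. III}, J. Algebra
\textbf{284} (2005), 435--461.

\bibitem[Pio19]{Pio}
D.~Piontkovski, \emph{Algebras of linear growth and the dynamical
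Mordell--Lang conjecture}, Adv. Math. \textbf{343} (2019), 141--156.

\bibitem[PY26]{PY}
D.~Peng and J.~Yang, \emph{Finite exponent for periodic profinite
groups}, arXiv:2612.17142.

\bibitem[Sha94]{Sha}
A.~Shalev, \emph{Simple Lie algebras and Lie algebras of maximal class},
Arch. Math. (Basel) \textbf{63} (1994), 297--301.

\bibitem[Str13]{Str}
H.~Strade, \emph{Simple Lie algebras over fields of positive
characteristic. III. Completion of the classification}, de Gruyter, 2013.

\bibitem[SZ99]{SZ}
A.~Shalev and E.~I. Zelmanov, \emph{Narrow algebras and groups}, J. Math.
Sci. (New York) \textbf{93} (1999), 951--963.

\bibitem[Wil71]{Wil}
J.~S. Wilson, \emph{Groups with every proper quotient finite}, Proc.
Cambridge Philos. Soc. \textbf{69} (1971), 373--391.

\end{thebibliography}

\end{document}
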